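# Toric arrangements and projective surfaces with unsolvable word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a toric arrangement in $(\mathbb C^*)^2$, and a smooth complex projective surface, whose fundamental groups have unsolvable word problem. The same method shows that fundamental groups of complements of complex hyperplane arrangements can have torsion.

## 1. Introduction

De Concini and Procesi [DP] developed toric arrangements as the periodic version of hyperplane arrangements and described the cohomology of their complements. That cohomology is now well understood. The complements are formal [Du], they are minimal in the complexified case [dD], and their cohomology rings have presentations of Orlik–Solomon type [CDDMP]. Much less is known about their fundamental groups outside special classes, such as the fibre-type arrangements [BD]. We show that these groups can simulate arbitrary computations.

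**Theorem A.** Let $W\subset\mathbb N$ be recursively enumerable. There is a finite union of torsion cosets of one-dimensional subtori of $(\mathbb C^*)^2$, with complement $X$, and a computable sequence of words $w_n$ in generators of $\pi_1(X)$, such that $w_n=1$ if and only if $n\in W$.

**Theorem B.** The same conclusion holds for a suitable smooth complex projective surface. In particular, there is a Kähler group with unsolvable word problem.

**Theorem C.** Every finitely generated abelian group embeds in the fundamental group of the complement of a finite arrangement of lines in $\mathbb C^2$ defined over $\mathbb Q$. There is an arrangement of 896 lines whose group has an element of order two.

**Previous results.** Every finitely presented group is the fundamental group of a *singular* projective variety [Si, KK]. Groups of smooth projective varieties can fail to be residually finite [To], and can even be infinite with trivial profinite completion [HW]. Llosa Isenrich and Tessera ask whether all Kähler groups have solvable word problem, and whether they all satisfy an exponential isoperimetric inequality [LT, Questions 4 and 5]. Theorem B answers both negatively: for nonrecursive $W$, the Dehn function has no recursive bound. I know of no earlier smooth complex variety with unsolvable word problem.

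Whether hyperplane arrangement groups are torsion-free is a long-standing problem; see [FR] for a survey of problems on these groups. Torsion was known in their lower central series quotients of degree at least four [Su1, AGV], which does not give torsion in the groups. Theorem C settles the problem. By coning, it also holds for central arrangements in $\mathbb C^3$.

**Method.** We attach a triple commutator of meridians to each tetrahedron of a three-dimensional complex. These commutators satisfy the relations of the top cohomology group of the complex *exactly*, and not merely modulo higher commutators (§§2–3). They are detected by 3-cycles (§4). In a periodic arrangement the complex can be assembled from rescaled copies of finitely many blocks, with the scale factor storing the registers of a machine (§7).

Simulating machines by commutators is an idea of Kharlampovich [Kh]. The arithmetic encoding is that of Minsky and Conway [Mi, Co]. The topological tools descend from Randell and Salvetti [Ra, Sa], and the covers in §8 follow Hirzebruch [Hi].

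We write ${}^gu=gug^{-1}$ and $[g,u]=gug^{-1}u^{-1}$.

## 2. Patterns and a commutator identity

Let $A,B,C,D$ be disjoint, finite, totally ordered sets of *base colours*, and let $E\subset A\times B\times C\times D$ be a set of *chambers*. Write a chamber as $e=(a,b,c,d)=(p,q)$, with $p=(a,b)$ and $q=(c,d)$. The pairs that occur are the *marked pairs*. They form sets $P$ and $Q$, which we order lexicographically.

These data form a **pattern** if the bipartite graph with vertices $P\sqcup Q$ and edges $E$ has no 4-cycle.

The set of *colours* is $\mathcal M=A\sqcup B\sqcup C\sqcup D\sqcup E$. The *stars* are the sequences
$$\mathrm{St}(p)=(a,(p,q_1),\dots,(p,q_k),b),\qquad \mathrm{St}(q)=(c,(p_1,q),\dots,(p_l,q),d),$$
listing all chambers containing $p$, respectively $q$, with the $q_i$ and $p_i$ increasing. Two distinct colours are *adjacent* if they lie in a common star. Distinct stars share at most one colour.

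A *face* is a triple of base colours contained in a chamber. Let $T(E)$ be the abelian group with generators $t_e$, $e\in E$, and a relation $\sum_{e\supset F}t_e=0$ for each face $F$.

**Lemma 1.** Let $\mathcal M_0\subset\mathcal M$, and let $\mu_m$, $m\in\mathcal M_0$, be elements of a group satisfying:

* **(R1)** $\mu_m$ and $\mu_{m'}$ commute if $m,m'$ are not adjacent.
* **(R2)** For each star $\mathrm{St}(r)=(m_1,\dots,m_k)$ contained in $\mathcal M_0$, the product $z_r=\mu_{m_1}\cdots\mu_{m_k}$ commutes with every $\mu_{m_i}$.

For $e=(a,b,c,d)$ put
$$s_e=[\mu_c,[\mu_a,\mu_e]^{-1}].$$
Suppose all colours within ten adjacency steps of $e$ lie in $\mathcal M_0$. Then $s_e$ commutes with every $\mu_m$. Moreover, for each face $F$ of $e$, the elements $s_{e'}$ with $e'\supset F$ commute and have product $1$.

*Proof.* Write $m$ for $\mu_m$. All stars used below lie within ten steps of $e$. Every assertion has a mirror image, obtained by exchanging $(A,B,P)$ and $(C,D,Q)$.

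Let $N_r$ be the commutator subgroup of $\langle\mathrm{St}(r)\rangle$. The latter group is generated by the central element $z_r$ and all but any one of its colours. Hence:

$(*)$ $N_r$ is the commutator subgroup of the group generated by all but any one of the colours of $\mathrm{St}(r)$.

**Step 1.** *Every colour $m\notin\mathrm{St}(p)\cup C\cup D$ centralizes $N_p$.*

By $(*)$, we may assume that $m$ is adjacent to at least two colours of $\mathrm{St}(p)$. Then $m=(p',q)$, and there are exactly two: the chamber $(p,q)$ and a base colour $g$ common to $p$ and $p'$.

Let $S$ consist of the other colours of $\mathrm{St}(p)$. They commute with $m$. Since there are no 4-cycles, each is adjacent to no colour of $\mathrm{St}(p')$ except $g$, so it centralizes $N_{p'}$. The same then holds for the conjugates ${}^{g^j}v$, $v\in S$, because $g$ normalizes $N_{p'}$. Since ${}^m(g^j)\in N_{p'}g^j$, the element $m$ commutes with these conjugates. By $(*)$ they generate a group containing $N_p$. This proves Step 1.

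Using $(*)$ again gives $[N_p,N_{p'}]=1$ whenever $p\ne p'$.

**Step 2.** Fix $q=(c,d)$, with chambers $e_i=(p_i,q)$. Put $y=e_1\cdots e_k$ and $z=z_q=cyd=ydc$. Let $g=m^{\pm1}$ with $m\in A\cup B$, and put $u_i=[g,e_i]$ and $U=u_1\cdots u_k$. We claim that
$$[U,c]=[U,d]=1,\qquad {}^cu_i={}^{d^{-1}}u_i.\tag{1}$$

We have $u_i\in N_{p_i}$, and $u_i=1$ unless $m\in p_i$. By Step 1, $u_i$ commutes with $e_j$ and $u_j$ for $j\ne i$. Thus ${}^gy=Uy$ and ${}^gz=Uz$. Both $z$ and ${}^gz$ commute with $c,d$, so $U$ does too.

Also $Uz$ commutes with ${}^ge_i=u_ie_i$, which gives
$$({}^zu_i)\,e_i=U^{-1}u_ie_iU=e_iu_i.$$
So ${}^zu_i={}^{e_i}u_i={}^yu_i$. Hence $dc=y^{-1}z$ commutes with $u_i$, proving (1).

The element $y=z(dc)^{-1}$ commutes with $dc$ and normalizes $\langle c,d\rangle$. Therefore (1) also holds for the elements $y^{-1}u_iy=e_i^{-1}\,{}^ge_i$ and their product.

**Step 3.** Let $e=(p,q)=(a,b,c,d)$. Choose $g\in\{a,b^{-1}\}$ and $h\in\{c,d^{-1}\}$, and put $u=[g,e]$ and $w=e^{-1}\,{}^he$. As $g$ and $h$ commute,
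$$({}^hu)^{-1}u=e\cdot w({}^gw)^{-1}\cdot e^{-1}.\tag{2}$$
By Step 2 the left side is independent of $h$. By its mirror image the right side is independent of $g$. So both sides equal $s_e$ for all four choices.

Every colour $m\notin\mathrm{St}(p)\cup\mathrm{St}(q)$ commutes with $u$: use (R1) if $m\in C\cup D$, and Step 1 otherwise. It also commutes with at least one of $c,d$, and hence with ${}^hu$ by (1). Likewise it commutes with $w$ and ${}^gw$.

**Step 4.** In Step 2 write $U=uU'$, where $U'$ is the product over the chambers other than $e$. From ${}^hU=U$ we get
$$s_e={}^hU'\cdot U'^{-1}.$$
Apply Step 3 to the nontrivial factors of $U'$. For $g=a$, it shows that $s_e$ commutes with $b$ and with every $(p,q')$, $q'\neq q$. For $g=b^{-1}$, it shows that $s_e$ commutes with $a$. Thus $s_e$ commutes with $\mathrm{St}(p)\setminus\{e\}$.

The mirror argument, applied to (2), shows that $e^{-1}s_ee$ commutes with $\mathrm{St}(q)\setminus\{e\}$, and therefore centralizes $N_q$. For $m\in\mathrm{St}(q)\setminus\{e\}$ we have $e^{-1}me\in mN_q$, so $s_e$ commutes with $m$. Consequently $s_e$ commutes with every colour except possibly $e$. By $(*)$ it centralizes every $N_r$.

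Now consider the chambers $e_i$ containing the face formed by $q$ and the colour of $g$. For these, ${}^hu_i=u_is_{e_i}^{-1}$. Multiplying and using ${}^hU=U$ gives $\prod_i s_{e_i}^{-1}=1$. All factors other than $s_e^{-1}$ commute with $e$, so $s_e$ does too. The mirror argument gives the relations for the other two faces. ∎

## 3. The identity in an arrangement group

### 3.1 Statement

Fix a pattern and distinct real slopes $\sigma_m$, $m\in\mathcal M$. A **coloured arrangement** is a locally finite set $\mathcal L$ of lines in $\mathbb R^2$ with these slopes, a line of slope $\sigma_m$ having colour $m$, such that:

* **(C1)** The slopes are monotone along each star.
* **(C2)** If three or more lines are concurrent, their colours lie in one star.

Let $M\subset\mathbb C^2$ be the complement of the complexified lines, and let $G=\pi_1(M)$.

A *level function* is an integer-valued function on base colours that is nondecreasing on each of $A,B,C,D$ and varies by at most one on each chamber. Give a pair or a chamber the level of its first entry. Levels of adjacent colours then differ by at most two.

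A *window* $I$ is $\mathbb Z$ or a half-line in $\mathbb Z$. A colour is *inner* if all integers within 2 of its level belong to $I$. It is *deep* if all integers within 30 do.

A *selection* $\ell$ assigns to each colour $m$ a line $\ell_m$ of slope $\sigma_m$, **not necessarily in $\mathcal L$**. It is *coherent on $I$* if, for each marked pair $r$ with level in $I$, the lines $\ell_m$, $m\in\mathrm{St}(r)$, are concurrent.

**Proposition 2.** To a selection $\ell$ coherent on $I$ one can assign elements $\mu_m\in G$, for $m$ inner, with the following properties.

1. $\mu_m$ is a positive meridian of $\ell_m$ if $\ell_m\in\mathcal L$, and $\mu_m=1$ otherwise.
2. (R1) and (R2) hold. Thus Lemma 1 applies to deep chambers $e$. Denote the resulting elements by $s_e(\ell)$.
3. Let $\ell,\ell'$ be coherent on $I,I'$, and let $e$ be deep for both. Suppose $\ell$ and $\ell'$ agree on a set of colours $Y\ni e$, and no colour of $Y$ with level within 5 of that of $e$ is adjacent to a colour outside $Y$. Then $s_e(\ell)$ and $s_e(\ell')$ are conjugate.

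The rest of this section proves the proposition.

### 3.2 Sheets

Call $Z\subset\mathcal M$ *admissible* if it meets each star in an initial or final segment. Let $U_Z\subset M$ consist of the points $x+i\xi$ with this property: for each line of $\mathcal L$ through $x$, of colour $m$, the number $\xi_2-\sigma_m\xi_1$ is positive if $m\in Z$ and negative otherwise.

The set $U_Z$ is open. Its fibres over $x\in\mathbb R^2$ are convex, and they are nonempty by (C1) and (C2). It therefore deformation retracts onto a section and is contractible.

Fix a real base point $x_0\in M$. For real $x\in M$, let $\alpha_Z(x)$ be the unique path class in $U_Z$ from $x_0$ to $x$. If $m\notin Z$ and both $Z$ and $Z+m:=Z\cup\{m\}$ are admissible, put
$$\gamma_{Z,m}(x)=\alpha_Z(x)\,\alpha_{Z+m}(x)^{-1}\in G.$$

The lines of colour $m$ cut $\mathbb R^2$ into *$m$-strips*. The two sheets agree over each strip, so $\gamma_{Z,m}$ depends only on the strip. It equals $1$ on the strip of $x_0$. If $v^-,v^+$ are the strips just below and above a line, then $\gamma_{Z,m}(v^+)\gamma_{Z,m}(v^-)^{-1}$ is a positive meridian of that line.

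Suppose $Z,Z+m,Z+n,Z+m+n$ are admissible. Every $m$-strip $v$ meets every $n$-strip $w$, so
$$\gamma_{Z,m}(v)\,\gamma_{Z+m,n}(w)=\gamma_{Z,n}(w)\,\gamma_{Z+n,m}(v).$$
Taking $v$ or $w$ to contain $x_0$ yields
$$\gamma_{Z+n,m}=\gamma_{Z,m},\qquad \gamma_{Z+m,n}=\gamma_{Z,n},\qquad[\gamma_{Z,m}(v),\gamma_{Z,n}(w)]=1.\tag{3}$$

### 3.3 An auxiliary diagram

We draw a diagram with one curve for each colour. It depends only on the pattern. Embed each ordered set $A,B,C,D$ in $\{1,\dots,n\}$, put $R=n^2+n$, and draw the lines
$$a:\ y=R(2na-Kx),\qquad b:\ y=R(2b+Kx),$$
$$c:\ y=2nc+K(x-1),\qquad d:\ y=2d-K(x-1).$$
As $K\to\infty$, the *grid points* $a\cap b$ and $c\cap d$ tend to $(0,R(na+b))$ and $(1,nc+d)$. Their heights are in lexicographic order. Identify marked pairs with grid points. For each chamber $(p,q)$ draw the *diagonal* line through $p$ and $q$. Its *middle arc* is the part between them.

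Restrict to a rectangle that contains all grid points and all crossings of diagonals, and which the diagonals leave through its vertical sides. Take $K$ so large that the base lines stay in two thin vertical bands.

Extend the rectangle both upwards and downwards, continuing the base curves in each extension as follows. Give each of the bundles $A,B,C,D$ a half twist, and then pass $A\cup B$ across $C\cup D$. Finally, perturb so that all unmarked crossings are double. The diagram has these properties.

* **(D1)** The curves of a star meet only at its marked point. On the side facing the middle, they occur from bottom to top in the order of the star.
* **(D2)** A curve of $C\cup D$ not through $q$ crosses all diagonals through $q$ on the same side of $q$. The same holds for $A\cup B$ and $p$.
* **(D3)** Let $q<q'$. The diagonals $(p,q)$ and $(p',q')$ cross in their middle arcs if $p>p'$, and to the right of $q,q'$ if $p<p'$.
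* **(D4)** Nonadjacent base curves cross at a grid point or in both extensions.

Each curve has an upper side, determined by its straight part. For a region $\omega$, let $Z(\omega)$ be the set of curves having $\omega$ on their upper side. It is admissible by (D1).

For $I=\mathbb Z$, let $\Omega$ be the whole open extended rectangle. If $I$ is bounded above, delete the upper extension. Also cut each thin band at a height separating the grid points with level in $I$ from the others, and delete its upper part. If $I$ is bounded below, proceed symmetrically.

In each case $\Omega$ is simply connected and meets each base curve in an arc. It contains exactly the grid points with level in $I$. It contains every diagonal belonging to a star that has an inner colour.

### 3.4 Labels

Let $v_m^-,v_m^+$ be the $m$-strips just below and above $\ell_m$. They coincide if $\ell_m\notin\mathcal L$. To a step from a region $\omega$ of $\Omega$ to a region $\omega'$, across $m$ to its upper side, attach the element $\gamma_{Z(\omega),m}(v_m^-)$. The reverse step gets its inverse.

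At each crossing in $\Omega$, the selected lines of the colours involved are concurrent. Hence their strips $v_m^-$ have a common point, and the product around the crossing telescopes to $1$. Since $\Omega$ is simply connected, there are elements $\theta(\omega)\in G$, unique up to a common left factor, with
$$\theta(\omega')=\theta(\omega)\,\gamma_{Z(\omega),m}(v_m^-).$$
Label the arc between $\omega$ and $\omega'$ by
$$\theta(\omega)\,\gamma_{Z(\omega),m}(v_m^+)\,\theta(\omega')^{-1}.\tag{4}$$
This is a meridian of $\ell_m$ if $\ell_m\in\mathcal L$, and is $1$ otherwise.

At a crossing of $k$ curves, there are two routes from the region below all of them to the region above all of them. Let the labels along these routes be $g_1,\dots,g_k$ and $g'_k,\dots,g'_1$, with $g_i,g_i'$ on the same curve.

By (C1), for any initial or final segment of these $k$ colours, there is a real point $x$ near the common point of the selected lines that lies above exactly the lines of that segment. Along both routes, the product of the elements $\theta(\omega)\gamma_{Z(\omega),m}(x)\theta(\omega')^{-1}$ telescopes to the same value. Hence, for all $i$,
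$$g_1\cdots g_i=g_i'\cdots g_1',\qquad g_i\cdots g_k=g_k'\cdots g_i'.\tag{5}$$

These are Randell's relations. They show that at a double crossing both labels continue unchanged and commute. At a marked point, the two base labels continue unchanged. Moreover $g_1\cdots g_k$ equals all its cyclic permutations, so it commutes with every $g_i$.

Define $\mu_m$ to be the label of the curve $m$ for a base colour, and the label of the middle arc for a chamber. This gives part 1 and (R2).

### 3.5 Proof of (R1)

Write $m$ for $\mu_m$. For two base colours, use (D4).

Let $q=(c,d)$ have chambers $e_1,\dots,e_k$, with labels $e_i^+$ to the right of $q$. By (5),
$$\langle e_1^+,\dots,e_i^+\rangle={}^c\langle e_1,\dots,e_i\rangle,\qquad \langle e_i^+,\dots,e_k^+\rangle={}^{d^{-1}}\langle e_i,\dots,e_k\rangle.\tag{6}$$
By (D2), a colour of $C\cup D$ outside $q$ centralizes either $\langle e_1,\dots,e_k\rangle$ or $\langle e_1^+,\dots,e_k^+\rangle$. It commutes with $c$ or with $d$, so by (6) it centralizes both. Together with the mirror argument, this proves (R1) for a base colour and a chamber.

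Now let $e=(p,q)$ and $e'=(p',q')$, with $q=(c,d)<q'=(c',d')$. If $p>p'$, they commute by (D3). If $p<p'$, then (D3) and (6) give $[{}^ce,{}^{d'^{-1}}e']=1$.

Assume $d\ne d'$. The case $d=d'$, where $c\ne c'$, is symmetric: exchange $C$ and $D$, and reverse the orders and the multiplication. Since $d'$ commutes with ${}^ce$, we obtain
$$[{}^c(p,q),(p',q')]=1\quad\text{for all such chambers with }p<p'.\tag{7}$$
If $c\ne c'$, then $c$ commutes with $e'$ and we are done. Suppose $c=c'$. At least one of $(p',q)$ and $(p,q')$ is not a chamber.

*Case $(p',q)\notin E$.* The element $e'$ commutes with $d$, with ${}^c(p'',q)$ for $p''<p'$, and with $(p'',q)$ for $p''>p'$. Together with $z_q$, these elements generate $\langle\mathrm{St}(q)\rangle$. Indeed
$$z_q={}^cy_<\cdot c\cdot y_>\cdot d,$$
where $y_<,y_>$ are the products of the earlier and later chambers. Thus $e'$ centralizes $N_q$. By (7) it commutes with $e\in{}^ce\,N_q$.

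*Case $(p,q')\notin E$.* The element ${}^ce$ commutes with $d'$, with ${}^c(p'',q')$ for $p''<p$, and with $(p'',q')$ for $p''>p$. As before it centralizes $N_{q'}$. By (7) it commutes with ${}^ce'$, so $[e,e']=1$.

This proves part 2.

### 3.6 Proof of part 3

Let $e=(p,q)=(a,b,c,d)$ have level $l$. Walk from the region below $p$ to the region below $q$, staying just below the middle arc of $e$. Add one side step across $e$. Normalize $\theta=1$ at the start. The steps of this walk determine $\mu_a,\mu_e,\mu_c$ through (4).

The colours crossed are chambers of level within 2 of $l$, and base colours $a'\ge a$, $b'\le b$, $c'\ge c$, $d'\le d$. Any two adjacent colours in this list have levels within 4 of $l$. So no crossed colour in $Y$ is adjacent to a crossed colour outside $Y$.

It follows that $(Z(\omega)\cap Y)\cup(Z(\omega')\setminus Y)$ is admissible for any two regions $\omega,\omega'$ of the walk. Apply (3) to this grid of admissible sets. Every value of $\gamma$ at a step with colour outside $Y$ commutes with every value at a step with colour in $Y$. The former factors therefore cancel from $\mu_a,\mu_e,\mu_c$. What remains depends only on $\ell|_Y$. ∎

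## 4. Detecting the commutators

A *cell* of a coloured arrangement is a chamber $e=(a,b,c,d)$ together with lines $L_a,L_b,L_c,L_d,L_e\in\mathcal L$ of those colours, such that $L_e$ passes through $L_a\cap L_b$ and $L_c\cap L_d$.

A *cycle* with values in an abelian group $T$ is a function $t$ on cells with two properties. Each line lies in only finitely many cells of its support. For each triple of base lines, the sum of $t$ over the cells containing that triple is zero.

Let $G_j$ denote the lower central series of $G$, with $G_1=G$.

**Lemma 3.** A cycle $t$ determines a homomorphism $\varphi:G_3/G_4\to T$ with the following property. Let $\kappa$ be a cell whose line $L_e$ belongs to no other cell of the support. Then $\varphi([\mu_c,[\mu_a,\mu_e]])=t(\kappa)$ for any positive meridians of $L_c,L_a,L_e$.

If $T=\mathbb F_2$, then $G$ has a quotient of exponent dividing 4 in which every $g\in G_3$ with $\varphi(g)\neq0$ survives.

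*Proof.* The usual sweep presentation [Ra; OT, §5.3] has one meridian generator per line. At a point $v$ on $k$ lines it has $k-1$ commutator relators, with quadratic initial forms
$$\Big[L,\sum_{L'\ni v}L'\Big]\qquad(L\ni v,\text{ one line omitted}).\tag{8}$$
This also holds for infinite $\mathcal L$. Choose a generic origin and exhaust $\mathbb R^2$ by the diamonds $K|x_1|+|x_2|<N$, with $K>\max|\sigma_m|$. When one sweeps outwards from the vertical axis, lines leave a diamond but never enter it. Then take the direct limit over $N$.

Let $V$ be the free abelian group on $\mathcal L$, and let $J\subset\Lambda^2V$ be spanned by the forms (8). These forms are independent, also modulo 2. Indeed, if $L_0$ is the line omitted at $v$, then $L\wedge L_0$ occurs in just one of them. So a product of conjugates of relators lies in the third lower central term of the free group only if each relator has total exponent zero. By the Magnus–Witt theorem, $G_3/G_4$ is therefore the degree-three part $\mathfrak h_3$ of $\mathfrak h=\mathrm{Lie}(V)/(J)$; compare [PS]. Explicitly, it is $V\otimes\Lambda^2V$ modulo $V\otimes J$ and the Jacobi relations.

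For a cell, let $a^*,b^*,c^*,d^*,e^*$ be the coordinate functions of its lines. Put $u=a^*-b^*$ and $w=c^*-d^*$. Define
$$\varphi=\sum_\kappa t(\kappa)\Big(w\otimes\big(u\wedge(e^*-a^*)\big)+u\otimes\big(w\wedge(e^*-c^*)\big)\Big).$$

Each 2-form here is a product of two functionals with coefficient sum zero, supported on the lines through one point. It kills (8) at that point. It also kills (8) at any other point, since at most one line of its support passes there. So $\varphi$ vanishes on $V\otimes J$.

The cyclic sum of the term belonging to $\kappa$ is
$$u\wedge w\wedge(a^*-c^*)=b^*\wedge c^*\wedge d^*-a^*\wedge c^*\wedge d^*+a^*\wedge b^*\wedge d^*-a^*\wedge b^*\wedge c^*.$$
These terms sum to zero because $t$ is a cycle. So $\varphi$ descends to $\mathfrak h_3$, and its value on $[L_c,[L_a,L_e]]$ is as stated.

For the last assertion, take the free associative $\mathbb F_2$-algebra on variables $X_L$, truncated above degree three. Send the generators of $G$ to $1+X_L$, and divide by the ideal generated by the elements $r-1$, for $r$ a relator. By independence of (8), this ideal meets degree three in $V\otimes J+J\otimes V$ modulo 2. Thus the degree-three part of the quotient is that of the enveloping algebra of $\mathfrak h\otimes\mathbb F_2$. By Poincaré–Birkhoff–Witt it contains $\mathfrak h_3\otimes\mathbb F_2$. An element $g\in G_3$ maps to $1$ plus its class. Finally, $(1+x)^4=1$ for every $x$ in the augmentation ideal. ∎

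## 5. Constructing patterns and lines

### 5.1 Blocks

Cubulate the torus $(\mathbb R/N\mathbb Z)^3$, with $N$ large and even. Let $A,B$ be its even and odd vertices, and $C,D$ its even and odd cubes. Declare $(a,b,c,d)$ a chamber when $ab$ is an edge of a square $c\cap d$. Two squares share at most one edge, so this is a pattern.

The tetrahedra spanned by $a,b$ and the centres of $c,d$ triangulate the torus. Let $\varepsilon(e)=\pm1$ be the orientation of the ordered tetrahedron $e$. Each face lies in exactly two chambers, of opposite sign.

A *block* is such a torus with some chambers deleted. These are its *ports*, and we take them at mutual distance at least 20. A *junction* is a quadruple of base colours, one of each letter. Given finitely many blocks and junctions, identify the four colours of each port with those of a junction. Different ports of one block must go to different junctions.

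The result is a pattern. Indeed, a cycle in the graph on $P\sqcup Q$ that uses more than one block contains a path, within one block, between two distinct pairs belonging to ports. That path has length at least five: either the ports are far apart, or the path closes up with a deleted edge.

Each block remains connected across faces. The face relations therefore say exactly this:

**(B)** Within a block $\beta$, we have $t_e=\varepsilon(e)\tau_\beta$ for a single element $\tau_\beta$. At each junction, $\sum\varepsilon(\text{port})\,\tau_\beta=0$, summed over the attached ports.

### 5.2 Lines

Choose positive rational *weights* $o(e,m)$, for each chamber $e$ and base colour $m\in e$. We require that, for each marked pair $(m,m')$, the ratio $o(e,m)/o(e,m')$ is the same for all chambers containing that pair.

Given linear forms $f_m$ on $\mathbb R^2$ for the base colours, and a chamber $e=(a,b,c,d)$, define points
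$$p_e=\{f_a=o(e,a),\ f_b=o(e,b)\},\qquad q_e=\{f_c=o(e,c),\ f_d=o(e,d)\}.$$
Define the linear form $f_e$ by $f_e(p_e)=f_e(q_e)=1$. Let $\sigma_m$ be the slope of the level lines of $f_m$.

**Lemma 4.** For any such weights, there is a nonempty open set of real base forms for which all $f_e$ are defined, all slopes are finite, and (C1) holds.

*Proof.* Number the base colours as in §3.3. Choose $R$ large compared with the weights and their inverses, then $\delta>0$ small, and then $\eta>0$ smaller still. Put
$$f_a=-y-R^{na}x,\quad f_b=\frac{y}{\delta R^b},\quad f_c=-\frac{x}{\eta^2R^{nc}},\quad f_d=-\frac1\delta\Big(\frac{x}{\eta^2}+\frac{y}{\eta R^d}\Big).$$
Writing $o_m=o(e,m)$, one computes
$$\sigma_e=-\zeta_p+\eta R^{na}R^{nc+d}\,\frac{o_c-\delta R^{-nc}o_d}{o_a+\delta R^bo_b}+O(\eta^2),\qquad \zeta_p=\frac{\delta R^{na+b}o_b}{o_a+\delta R^bo_b}.$$
The number $\zeta_p$ depends only on $p$, increases with $p$, and lies in $(0,R^{na})$.

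Thus slopes increase along $\mathrm{St}(p)$, from $\sigma_a=-R^{na}$ to $\sigma_b=0$. Tilt the vertical lines of $C$ slightly so that they have very large positive slopes. Then slopes decrease along $\mathrm{St}(q)$, ending at $\sigma_d=-R^d/\eta$. All these inequalities are open conditions. ∎

**Lemma 5.** Let all weights be $1$. For Zariski-generic base forms, the lines $f_m=1$, $m\in\mathcal M$, are pairwise nonparallel, and three are concurrent only if their colours lie in one star.

*Proof.* Work projectively, with generic origin and line at infinity. A marked point $p$ lies on no line outside its star. For base lines this is clear. For a diagonal $(p',q')$ with $p'\neq p$, move $q'$ while fixing $p,p'$. The same argument applies to $q$.

So in any unwanted concurrent triple, no two colours are adjacent. If one is a base colour, move its line; the other two stay fixed. Otherwise the triple consists of chambers $(p_i,q_i)$ with distinct $p_i$. Three edges of a bipartite graph form a forest, so some $p_i$ contains a base colour not in the other two. Moving that base line turns one diagonal about $q_i$ and fixes the others. In either case the concurrency is destroyed. ∎

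## 6. Proof of Theorem C

For any pattern, take all weights equal to $1$ and choose rational forms satisfying Lemmas 4 and 5. The lines $f_m=1$ form a finite coloured arrangement, and they constitute a selection coherent on $\mathbb Z$.

Proposition 2 and Lemma 1 give a homomorphism $T(E)\to G_3$, $t_e\mapsto s_e$. Apply Lemma 3 to the tautological cycle $e\mapsto t_e$. The resulting map $G_3\to T(E)$ sends $s_e$ to $-t_e$. Hence $T(E)$ embeds in $G$, and it is also a direct summand of $G_3/G_4$.

By (B), a block without ports gives $T(E)=\mathbb Z$. Using $n$ blocks, with junction relations $\tau_i-\tau_{i+1}=0$ and $\tau_1+\dots+\tau_n=0$, gives $\mathbb Z/n$. Disjoint unions give direct sums.

For the explicit example, replace the torus by the quotient of $\mathbb R^3$ by the translations $(4,0,0)$, $(0,4,0)$ and the map $(x,y,z)\mapsto(y,x,z+4)$. These preserve both parities and generate a group whose nontrivial elements move every point at least distance 4. We obtain a pattern with 64 vertices, 64 cubes and 768 chambers, so 896 colours. Each face lies in two chambers. The manifold is nonorientable, so the connected graph of chambers and faces is not bipartite. Hence $T(E)=\mathbb Z/2$. ∎

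## 7. Proof of Theorem A

### 7.1 The machine and its pattern

Register machines compute all partial recursive functions [Mi]. Each instruction either increments a register, or decrements a register if it is positive and otherwise branches. Choose a deterministic machine with registers $1,\dots,r$ that behaves as follows. Started with $n$ in register 1 and zero elsewhere, it halts exactly when $n\in W$, and it then has $n$ in register 1.

Let $\mathcal G$ be the directed graph consisting of two copies of its state diagram and one further arrow $\beta_*$, from the first start state to the second.

Take a junction of level 0 for each vertex of $\mathcal G$. Replace each arrow $\beta$ by a chain of 201 two-port blocks, whose junctions have levels
$$0,1,\dots,100,100,\dots,1,0.$$
The first 100 blocks form the *ascending leg*, the next is the *middle block*, and the last 100 form the *descending leg*. The colours of a leg are all colours of its blocks except those of its level-0 junction.

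Give the remaining base colours of each block the smaller of its two junction levels. Order $A,B,C,D$ compatibly with the levels.

Choose rational forms as in Lemma 5 for this pattern. Choose a prime $\rho$ at which these forms are integral and all the nonzero determinants involved in defining them and in Lemma 5 are units. Put $\Sigma=1+\rho\mathbb Z$, and choose distinct primes $\varpi_0,\dots,\varpi_r\in\Sigma$.

Assign to each arrow a multiplier and a periodic set:

| Arrow $\beta$ | $\lambda_\beta$ | $S_\beta\subset\Sigma$ |
|---|---|---|
| increment register $j$ | $\varpi_0\varpi_j$ | all $k$ |
| decrement register $j$ | $\varpi_0/\varpi_j$ | $k$ divisible by $\varpi_j$ |
| register $j$ is zero | $\varpi_0$ | $k$ prime to $\varpi_j$ |
| $\beta_*$ | $1$ | $k$ prime to every $\varpi_j$, $j\ne1$ |

Then $\lambda_\beta\equiv1\pmod\rho$, and $\lambda_\beta S_\beta$ is a periodic subset of $\Sigma$.

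The *configuration graph* has vertices $(i,k)$, with $i$ a vertex of $\mathcal G$ and $k\in\Sigma$. For each arrow $\beta:i\to j$ and each $k\in S_\beta$, it has an edge $(\beta,k)$ joining $(i,k)$ to $(j,\lambda_\beta k)$. The exponent of $\varpi_j$ in $k$ records register $j$, and the exponent of $\varpi_0$ is a clock. Put $\epsilon_n=(\beta_*,\varpi_1^n)$.

**Lemma 6.** If $n\notin W$, then $\epsilon_n$ lies on a simple bi-infinite path. If $n\in W$, its component is a finite tree.

*Proof.* In the first case, follow the computation in both copies. The clock prevents repetitions.

In the second case, consider in one copy all configurations leading to the same halting configuration as input $n$. By determinism they form a tree, which is a component once the $\beta_*$-edges are removed. It is finite, because valences are finite and the nonnegative clock decreases at each backward step. The halting configuration determines the input, so this tree meets no $\beta_*$-edge other than $\epsilon_n$. ∎

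### 7.2 The arrangement

Put $o(e,m)=\lambda_\beta$ when $e$ lies in the middle block of $\beta$ and $m$ belongs to the junction on its descending side. Put all other weights equal to $1$. These weights satisfy the condition of §5.2.

The $\rho$-integral rationals in a given residue class are dense in $\mathbb R$. So we can choose rational base forms in the open set of Lemma 4 that are congruent modulo $\rho$ to those chosen in §7.1. All weights are $1$ modulo $\rho$, so the forms $f_e$ are also congruent to the earlier ones.

Define
$$S_m=\begin{cases}\Sigma& m\text{ in a level-0 junction},\\ \lambda_\beta S_\beta& m\text{ in the descending leg of }\beta,\\ S_\beta& m\text{ any other colour of the chain of }\beta,\end{cases}$$
and let
$$\mathcal L=\big\{\{f_m=k\}: m\in\mathcal M,\ k\in S_m\big\}.$$
Modulo $\rho$, every line of colour $m$ reduces to the earlier line $f_m=1$. Hence the slopes are distinct and (C2) holds. So $\mathcal L$ is a coloured arrangement.

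Let $N$ be a common period of the sets $S_m$. Choose a lattice $\Lambda=\nu\mathbb Z^2$, with $\nu$ a positive integer, such that $f_m(\Lambda)\subset2N\mathbb Z$ for all $m$. Then $X=M/\Lambda$ is the complement of finitely many torsion cosets of subtori in $\mathbb C^2/\Lambda\cong(\mathbb C^*)^2$, and $G\subset\pi_1(X)$.

For $k\in\Sigma$ define two selections.

* $\ell_k^-$ selects $f_m=k$ for every $m$. It is coherent on levels less than 100.
* $\ell_k^+$ selects $f_m=\lambda_\beta k$ on the descending leg of each $\beta$, and $f_m=k$ elsewhere. By the choice of weights, it is coherent on positive levels.

Fix chambers $e_\beta,e'_\beta$ of level 50 in the ascending and descending legs of $\beta$. They are deep for both windows. For an edge $(\beta,k)$ put
$$s(\beta,k)=s_{e_\beta}(\ell_k^-),\qquad s'(\beta,k)=s_{e'_\beta}(\ell^-_{\lambda_\beta k}),\qquad w_n=s(\epsilon_n).$$

The word $w_n$ is computable from $n$. Formula (4) expresses it in terms of paths $\alpha_Z(x)$ with computable rational endpoints. Each is represented by a polygonal path in $\mathbb R^2$ that detours around each line it crosses, on the side prescribed by $Z$. Modulo $\Lambda$ there are only finitely many regions and walls, and hence finitely many such elementary crossings. Recording them gives a word in a fixed finite generating set of $\pi_1(X)$.

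### 7.3 If $n\in W$, then $w_n=1$

Apply Proposition 2(3), with $Y$ the set of colours of a leg. It shows that $s(\beta,k)$ and $s'(\beta,k)$ are conjugate to $s_{e_\beta}(\ell_k^+)$ and $s_{e'_\beta}(\ell_k^+)$ respectively. The face relations in the upper half of the chain make the latter two elements equal or inverse. Thus
$$s(\beta,k)=1\iff s'(\beta,k)=1.$$
Call the edge *dead* when these elements are trivial.

Now fix a vertex $(i,k)$ and use $\ell_k^-$. The face relations in the lower halves of the legs at $i$, together with those at the junction $i$, give
$$\prod_{\text{legs at }i}s_{e(\text{leg})}(\ell_k^-)^{\pm1}=1,$$
where $e(\text{leg})$ is the chosen chamber of level 50.

If $k\notin S_{e(\text{leg})}$, the selected line is absent from $\mathcal L$, and that factor is trivial by Proposition 2(1). The remaining factors are exactly the elements $s$ or $s'$ of the edges at $(i,k)$. Therefore, if all but one of the edges at a vertex are dead, so is the last.

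Removing leaves successively shows that all edges of a finite tree component are dead. By Lemma 6, $w_n=1$.

### 7.4 If $n\notin W$, then $w_n\neq1$

Take a simple bi-infinite path through $\epsilon_n$. For each edge $(\beta,k)$ of the path and each chamber $e$ in the chain of $\beta$, take the cell with lines
$$f_e=k',\qquad f_m=k'o(e,m)\quad(m\in e).$$
Here $k'=\lambda_\beta k$ in the descending leg, and $k'=k$ otherwise. All these lines belong to $\mathcal L$.

The lines $f_e=k'$ of these cells are pairwise distinct, and each base line occurs only finitely often. Each triple of base lines occurs zero or two times. Within a chain this holds by construction. At a level-0 junction it holds because each vertex of the path has two path edges.

The cells therefore form a cycle over $\mathbb F_2$. By Lemma 3,
$$w_n\text{ survives in a quotient of }G\text{ of exponent dividing }4.\tag{9}$$
This proves Theorem A. ∎

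## 8. Proof of Theorem B

Consider the abelian surface
$$\mathbf A=\mathbb C^2/(\Lambda+i\Lambda)\cong(\mathbb C/\mathbb Z[i])^2.$$
The complexified lines of $\mathcal L$ project to a finite union $\Delta$ of elliptic curves. Let $\widehat M\subset M$ be the preimage of $\mathbf A\setminus\Delta$. Put $\Gamma=\pi_1(\mathbf A\setminus\Delta)$ and $\widehat G=\pi_1(\widehat M)$, a normal subgroup of $\Gamma$.

For small $\delta>0$, the set $M\cap\{|\operatorname{Im}z|<\delta\}$ lies in $\widehat M$. Its inclusion in $M$ is a $\Lambda$-equivariant homotopy equivalence, by rescaling imaginary parts. We obtain a homomorphism $j:\pi_1(X)\to\Gamma$ with $j(G)\subset\widehat G$. The composite $G\to\widehat G\to G$ is the identity.

Blow up the singular points of $\Delta$, obtaining a surface $\widetilde{\mathbf A}$ with a simple normal crossing boundary. Let $H\subset\Gamma$ be the normal closure of the fourth powers of all boundary meridians. These meridians lie in $\widehat G$, so $H$ is generated by fourth powers of elements of $\widehat G$. It is therefore killed by the composite of $\widehat G\to G$ with the quotient in (9). Hence
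$$j(w_n)=1\text{ in }\Gamma/H\iff n\in W.\tag{10}$$

It remains to realize a finite-index subgroup of $\Gamma/H$ by a smooth projective surface. Each component $F$ of $\Delta$, given by $f_m=k$, is a fibre of
$$\mathbf A\longrightarrow\mathbb C/\big(f_m(\Lambda)+if_m(\Lambda)\big).$$
The equation $f_m=k+N$ defines a different fibre $F'\subset\Delta$. Pulling back a character of the twice-punctured base curve gives $\chi_F:\Gamma\to\mathbb Z/4$. It has value $1$ on the meridian of $F$, value $-1$ on that of $F'$, and value $0$ on the meridians of the other components of $\Delta$. Let $\chi$ be the product of these characters.

The curves through a singular point of $\Delta$ have distinct directions, so their meridians have $\mathbb Z/4$-independent images under $\chi$. The meridian of the exceptional curve maps to their sum. At every node of the boundary, the two local meridians therefore generate $(\mathbb Z/4)^2$.

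Let $S$ be the normalization of $\widetilde{\mathbf A}$ in the finite cover defined by $\ker\chi$. Over the boundary this cover is locally $(z,w)\mapsto(z^4,w)$ or $(z,w)\mapsto(z^4,w^4)$. So $S$ is a smooth connected projective surface. Filling in the boundary kills precisely the conjugates of the fourth powers of meridians, so
$$\pi_1(S)=\ker\chi/H.$$

This group has finite index in $\Gamma/H$ and contains the commutators $j(w_n)$. Reidemeister–Schreier rewriting expresses them computably in its generators. Theorem B now follows from (10). ∎

The machine construction uses periodicity in an essential way. We do not decide whether groups of finite hyperplane arrangements have solvable word problem.
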